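\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dPL}[1]{\delta_{\mathsf{PL},#1}}
\newcommand{\dTV}{\mathsf{d}_{TV}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}_{\mu}}

\title{A Logarithmic Brunn--Minkowski Inequality for Entropy\\ and Optimal Stability for Log-Concave Densities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the entropy of centered random vectors is concave under geometric averaging of moments. A special case is the logarithmic Brunn--Minkowski inequality for all convex bodies with barycenter at the origin, without any symmetry. From it we deduce that the deficit in the Pr\'ekopa--Leindler inequality for centered log-concave densities on $\R^n$ is at least a universal multiple of their squared total variation distance divided by $n$. This order is optimal, and it gives the conjectured factor $n^{-2}$ in the stability of the Brunn--Minkowski inequality for convex bodies. Examples show that neither the centering nor the dimensional factor can be removed. The results extend to log-concave reference measures. The proofs rest on a Bochner-type inequality for the moment map.
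\end{abstract}

\section{Introduction}

Let $X\sim\mu$ and $Y\sim\nu$ be random vectors on $\R^n$ with densities $f$ and $g$, write $h(X)=-\int f\log f$ for the entropy, and fix $t\in(0,1)$. For independent $X$ and $Y$, the entropy power inequality (EPI) of Shannon and Stam may be written as
\[
h(\sqrt t\,X+\sqrt{1-t}\,Y)\ge t\,h(X)+(1-t)h(Y).
\]
Its geometric counterpart is the Pr\'ekopa--Leindler inequality, which says that
\[
\dPL{t}(\mu,\nu):=\log\int_{\R^n}\ \sup_{z=tx+(1-t)y}f(x)^tg(y)^{1-t}\,dz
\]
is nonnegative. For uniform measures this is the Brunn--Minkowski inequality. The EPI and the Brunn--Minkowski inequality are both limiting cases of the sharp form of Young's inequality \cite{DCT}.

Courtade, Fathi and Pananjady \cite{CFP} proved that the EPI is stable for uniformly log-concave densities, with a constant independent of the dimension. Like the stability theorems of Figalli, Maggi and Pratelli \cite{FMP09,FMP10} in geometry, their proof uses the Brenier map. On the geometric side, however, the dependence on the dimension has remained far from what is conjectured, even for convex bodies. We therefore ask: \emph{in high dimension, how small must $\dPL{t}(\mu,\nu)$ be to force two log-concave densities to be close?}

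We answer this question up to a universal constant. The answer comes from a new inequality for entropy. For centered $X$ and $Y$, the EPI provides a vector whose entropy is at least the average of $h(X)$ and $h(Y)$, and whose second moments are the \emph{arithmetic} means of those of $X$ and $Y$. We show that the same entropy can be reached by a vector whose moments, in all norms at once, are at most the \emph{geometric} means. For bounded vectors this contains the logarithmic Brunn--Minkowski inequality for centered convex bodies.

We use the following notation. A random vector, measure or convex body is \emph{centered} if its barycenter is the origin. We write $\dTV(\mu,\nu)=\sup_A|\mu(A)-\nu(A)|$, and $D(\cdot\|\cdot)$ for relative entropy. A \emph{gauge} is a convex, positively homogeneous function $N:\R^n\to[0,\infty)$. Norms and the functions $(u\cdot x)_+$ are examples. The $L^p$ norm of the random variable $N(X)$ is $\|N(X)\|_p$. A convex body $K$ has volume $|K|$ and support function $s_K$. For bodies containing the origin in their interiors, set
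\[
K^tL^{1-t}:=\{x:\ u\cdot x\le s_K(u)^t s_L(u)^{1-t}\ \text{ for all }u\in\R^n\}\ \subset\ tK+(1-t)L .
\]

\subsection*{Organization}
Section \ref{subs:main} states the main results, Section \ref{subs:prior} compares them with earlier work, and Section \ref{subs:ex} gives the examples. The proofs are in Section \ref{sec:proofs}. Section \ref{sec:ext} treats other reference measures and some further consequences. Two auxiliary lemmas are proved in the Appendix.

\section{Main Results}

\subsection{Geometric means and stability for log-concave densities}\label{subs:main}

Our first theorem needs neither log-concavity nor symmetry.

\begin{theorem}\label{thm:entropy}
Let $p\in(1,\infty]$ and $t\in(0,1)$. Let $X,Y$ be centered random vectors on $\R^n$ with finite entropies and $|X|,|Y|\in L^p$. Then there is a centered random vector $Z$ such that
\[
h(Z)\ge t\,h(X)+(1-t)h(Y)
\]
and
\begin{equation}\label{eq:moments}
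\|N(Z)\|_p\le\|N(X)\|_p^{t}\,\|N(Y)\|_p^{1-t}\qquad\text{for every gauge }N .
\end{equation}
\end{theorem}

Take $p=\infty$, and let $X,Y$ be uniform on centered convex bodies $K,L$. The gauges $(u\cdot x)_+$ show that $Z\in K^tL^{1-t}$ almost surely, so $h(Z)\le\log|K^tL^{1-t}|$. This proves the following.

\begin{corollary}\label{cor:logBM}
For all centered convex bodies $K,L\subset\R^n$ and $t\in(0,1)$,
\[
|K^tL^{1-t}|\ge|K|^t|L|^{1-t}.
\]
\end{corollary}

The gap between the arithmetic and the geometric mean leads to our stability estimate.

\begin{theorem}\label{thm:stable}
Let $\mu,\nu$ be centered probability measures on $\R^n$ with log-concave densities. Then for all $t\in(0,1)$,
\begin{equation}\label{eq:stable}
\dPL{t}(\mu,\nu)\ge\frac{t(1-t)}{25\,n}\,\dTV^2(\mu,\nu).
\end{equation}
\end{theorem}

\begin{remark}
The deficit does not change when $\mu$ or $\nu$ is translated. Centering is thus no restriction here, and the theorem says that matching the barycenters is always a good translation. Both sides of \eqref{eq:stable} are invariant under linear maps. No curvature bound, spectral gap or normalization of the covariance is needed.
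\end{remark}

For convex bodies $K,L$, let $K',L'$ be their centered homothetic copies of volume one, and put $\mathsf A(K,L)=|K'\triangle L'|$.

\begin{corollary}\label{cor:BM}
Let $K,L\subset\R^n$ be convex bodies, and define $\theta$ by $\theta/(1-\theta)=(|K|/|L|)^{1/n}$. Then
\[
|K+L|^{1/n}\ge\big(|K|^{1/n}+|L|^{1/n}\big)\exp\left(\frac{\theta(1-\theta)}{100\,n^2}\,\mathsf A(K,L)^2\right).
\]
\end{corollary}

Indeed, $K+L$ is a translate of $(|K|^{1/n}+|L|^{1/n})(\theta K'+(1-\theta)L')$, and the uniform measures on $K'$ and $L'$ are at total variation distance $\mathsf A(K,L)/2$.

\subsection{Relation to Prior Work}\label{subs:prior}

Figalli, Maggi and Pratelli \cite{FMP09,FMP10} proved an estimate of the form of Corollary \ref{cor:BM}, with the optimal power $\mathsf A^2$ and with a constant of order $n^{-14}$ in place of $n^{-2}$. Segal \cite{Segal} improved this to $n^{-7}$, and Kolesnikov and Milman \cite{KM} to $n^{-5.5}$. Through progress on the Kannan--Lov\'asz--Simonovits (KLS) conjecture, now a theorem \cite{BKL}, the latter argument gives $n^{-5}$. Harutyunyan \cite{Har} conjectured that $n^{-2}$ is the correct order; see also the survey \cite{Bor}. Corollary \ref{cor:BM} proves this conjecture, and does not use the KLS theorem.

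For the Pr\'ekopa--Leindler inequality, B\"or\"oczky and De \cite{BD} obtained stability for log-concave functions in every dimension. The sharp exponent is due to Figalli, van Hintum and Tiba \cite{FvHT}; see also \cite{MR}. These works do not determine the dependence on $n$, as Theorem \ref{thm:stable} does. On the other hand, \cite{FvHT} also treats functions that are not log-concave, which we do not.

The logarithmic Brunn--Minkowski inequality was conjectured for origin-symmetric bodies by B\"or\"oczky, Lutwak, Yang and Zhang \cite{BLYZ}, who proved it in the plane. It was then established for unconditional bodies \cite{Sar} and under reflection symmetries \cite{BK}. Without symmetry the bodies must be positioned suitably. Xi and Leng \cite{XL} found a suitable position in the plane, and the conjecture for centered bodies is discussed in \cite{Bor}. Corollary \ref{cor:logBM} settles the inequality for centered bodies in all dimensions, though we do not classify the cases of equality. The idea that such inequalities improve the stability of the Brunn--Minkowski inequality appears, for symmetric bodies, in \cite{KM}.

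We understand that a proof of the origin-symmetric conjecture, also using moment maps, was announced by OpenAI in 2026. We have not been able to consult it, and no result from it is used below. We claim no novelty for the symmetric case, and our Lemma \ref{lem:bochner} may overlap with that work. The contribution here lies in the removal of symmetry, in the entropic inequality, and in the optimal stability estimates.

Our method has several sources. Deriving concavity from a variance bound by $L^2$ duality follows Cordero-Erausquin, Fradelizi and Maurey \cite{CFM}. Moment maps were developed in \cite{CEK,Kla}, and Fathi \cite{Fat} showed that they yield Stein kernels. Chen and Klartag \cite{CK} and Letwin \cite{Let} used them to bound the variance of quadratic forms. Lemma \ref{lem:bochner} is related to those computations, with the quadratic form replaced by an arbitrary test function.

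Finally, the stability theory of the EPI itself has been developed beyond \cite{CFP} in, for example, \cite{EM,EGK}. Our estimates concern its geometric counterpart, and we make no new claim about the deficit in the EPI.

\subsection{Optimality: Two Examples}\label{subs:ex}

\begin{proposition}
\begin{enumerate}
\item Corollary \ref{cor:logBM} fails for some bodies that contain the origin in their interiors but are not centered.
\item For $n\ge2$ and any $t\in(0,1)$, the constant $1/(25n)$ in \eqref{eq:stable} cannot be replaced by a number larger than $1/\lfloor n/2\rfloor$, nor can the exponent $2$ be lowered. The order $n^{-2}$ in Corollary \ref{cor:BM} is likewise optimal.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Proof of 1.} For $K=[-\epsilon,1]$ and $L=[-1,\epsilon]$ with $0<\epsilon<1$, the set $K^{1/2}L^{1/2}=[-\sqrt\epsilon,\sqrt\epsilon]$ has length less than $1+\epsilon$.

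\emph{Proof of 2.} Let $k=\lfloor n/2\rfloor$. Let $K$ be a centered box with $k$ sides of length $e^{\epsilon}$, $k$ sides of length $e^{-\epsilon}$, and one more side of length $1$ if $n$ is odd. Obtain $L$ by changing the sign of $\epsilon$. For the uniform measures on $K$ and $L$,
\[
\dPL{t}=k\log\big(1+4t(1-t)\sinh^2\epsilon\big),\qquad \dTV=1-e^{-2k\epsilon},
\]
and no translation decreases $\dTV$. Hence $\dPL{t}/\dTV^2\to t(1-t)/k$ as $\epsilon\downarrow0$. The case $t=1/2$ gives the claim about Corollary \ref{cor:BM}.
\end{proof}

\section{Discussion and Proofs}\label{sec:proofs}

The argument of \cite{CFP} transports a Gaussian onto $\mu$. Since our problem is linearly invariant, we instead use a Brenier map whose source is determined by $\mu$. Call a probability measure $\mu=e^{-V}dx$ \emph{regular} if $V$ is smooth on $\R^n$ and $\nabla^2V\succeq\epsilon\mathrm I$ for some $\epsilon>0$.

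\begin{theorem}[Moment maps, \cite{CEK,Kla,Fat,CEF}]\label{thm:moment}
Let $\mu$ be regular and centered. There is a smooth convex function $\varphi$ on $\R^n$ such that $\nabla\varphi$ is a diffeomorphism of $\R^n$ transporting the probability measure $e^{-\varphi(y)}dy$ to $\mu$. Moreover, $0\prec\nabla^2\varphi\preceq\epsilon^{-1}\mathrm I$.
\end{theorem}

Existence is proved in \cite{CEK}. For the Hessian bound see \cite{Kla} and \cite[Corollary 2.4]{Fat}. Smoothness follows from Caffarelli's regularity theory, in the form given in \cite{CEF}. The value of $\epsilon$ will not enter any of our estimates.

The proof has two main steps. We first prove a variance inequality that holds modulo affine functions. We then maximize entropy under the constraint that the mean is zero. The Lagrange multiplier of this constraint removes exactly the affine part of the variance, which is why no symmetry is needed.

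\subsection{A Bochner-type inequality}

Throughout this subsection $\mu$ is regular and centered. Let $\psi$ be the Legendre transform of $\varphi$, and put $G=\nabla^2\psi$ and $\tau=G^{-1}\preceq\epsilon^{-1}\mathrm I$. The change of variables formula reads
\begin{equation}\label{eq:MA}
V=x\cdot\nabla\psi-\psi-\log\det G .
\end{equation}
Subscripts on scalar functions denote derivatives, repeated indices are summed, and $A:B=\tr(A^{\top}B)$. We write $\dv v=\operatorname{div}v-\nabla V\cdot v$, and apply $\dv$ to matrices row by row. Define
\[
\mathcal Lu=\dv(\tau\nabla u),\qquad \Gamma(u,u')=\tau\nabla u\cdot\nabla u',\qquad Q_{kl}=\tr(\tau\,\partial_kG\,\tau\,\partial_lG).
\]
The operator $\mathcal L$ acts entrywise on matrices. We have $\int u\,\mathcal Lu'\,d\mu=-\int\Gamma(u,u')\,d\mu$ if one of $u,u'$ has compact support. The next identities are known \cite{Kla,Fat}, and we include their short proof.

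\begin{lemma}\label{lem:identities}
We have $\mathcal Lu=\tau:\nabla^2u-x\cdot\nabla u$ and $\mathcal L\tau=\tau(Q+\nabla^2V)\tau-\tau$.
\end{lemma}

\begin{proof}
Differentiating \eqref{eq:MA} gives $V_k=G_{ki}x_i-\tau^{ij}\psi_{ijk}$. Since $\partial_j\tau=-\tau(\partial_jG)\tau$, it follows that $\dv\tau=-x$, which is the first claim. Differentiating again gives $\mathcal LG=G+Q-\nabla^2V$. Finally,
\[
\mathcal L\tau=-\tau(\mathcal LG)\tau+2\tau^{ij}\,\tau(\partial_iG)\tau(\partial_jG)\tau=-\tau(\mathcal LG)\tau+2\tau Q\tau,
\]
where the last step uses the symmetry of $\psi_{ijk}$.
\end{proof}

In particular,
\begin{equation}\label{eq:commute}
\partial_a\mathcal Lu=\mathcal Lu_a+(\partial_a\tau):\nabla^2u-u_a .
\end{equation}
For $\chi\in C_c^\infty(\R^n)$, define
\[
H=\nabla^2\chi,\qquad M=\tau H\tau,\qquad v=-\dv M,\qquad w=-\dv v .
\]
Then, for every smooth function $F$,
\begin{equation}\label{eq:pairing}
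\int wF\,d\mu=\int v\cdot\nabla F\,d\mu=\int M:\nabla^2F\,d\mu .
\end{equation}

\begin{lemma}\label{lem:bochner}
We have $w=\mathcal L(\mathcal L+1)\chi$, and
\begin{equation}\label{eq:key}
\int w^2\,d\mu\ \ge\ \int\nabla^2V:\big(v\otimes v+M\tau^{-1}M\big)\,d\mu .
\end{equation}
\end{lemma}

\begin{proof}
The tensor $S^{ijk}=\tau^{il}\partial_l\tau^{jk}=-\tau^{il}\tau^{ja}\tau^{kb}\psi_{lab}$ is totally symmetric. By \eqref{eq:commute},
\[
(\dv M)^i=\dv(\tau^{ia}\,\tau\nabla\chi_a)=\tau^{ia}\mathcal L\chi_a+S^{iab}\chi_{ab}=\tau^{ia}\partial_a(\mathcal L+1)\chi .
\]
Thus $v=\tau\nabla q$ with $q=-(\mathcal L+1)\chi$, and $w=\mathcal L(\mathcal L+1)\chi$.

Each integrand below is a complete contraction of tensors. We may therefore evaluate it, at any given point, in linear coordinates in which $\tau=\mathrm I$ at that point. In such coordinates set
\[
A=(\partial_jv^i)_{ij},\qquad B=H,\qquad C_j=\partial_jH,\qquad S_j=\partial_j\tau .
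\]
The tensors $C$ and $S$ are totally symmetric, and $Q=\sum_jS_j^2$. The matrix $A$ is symmetric, since $A_{ij}=S^{ijk}q_k+q_{ij}$. Put
\[
\alpha=\sum_j\tr(S_jBC_j),\qquad\beta=\sum_j\tr(S_j^2B^2),\qquad\gamma=\sum_j\tr(S_jBS_jB),
\]
and $\omega=\nabla^2V:(M\tau^{-1}M)$. All integrals are with respect to $\mu$.

First, $A:B=\Gamma(v^i,\chi_i)$. Integrating by parts twice and using \eqref{eq:commute},
\[
\int A:B=-\int v^i\mathcal L\chi_i=-\int M^{il}\partial_l\mathcal L\chi_i=-\int M:\mathcal LH-\int\alpha+\int|B|^2 .
\]
Since $\partial_jM=C_j+S_jB+BS_j$, we have $-\int M:\mathcal LH=\int(|C|^2+2\alpha)$. Hence
\begin{equation}\label{eq:first}
\int A:B=\int\big(|B|^2+|C|^2+\alpha\big).
\end{equation}

Second, pair $\mathcal L\tau$ with $H\tau H$. By Lemma \ref{lem:identities}, $\mathcal L\tau:(H\tau H)=\beta+\omega-|B|^2$. Since $\partial_j(H\tau H)=C_jB+BS_jB+BC_j$, integration by parts gives
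\begin{equation}\label{eq:second}
\int\big(\beta+\omega-|B|^2\big)=-\int(2\alpha+\gamma).
\end{equation}

Combining \eqref{eq:first} and \eqref{eq:second},
\[
\int\big(2A:B-|B|^2-\omega\big)=\int\big(2|C|^2+4\alpha+\beta+\gamma\big).
\]
The integrand on the right is a sum of squares, by Lemma \ref{lem:tensor} in the Appendix. Since $|A|^2\ge2A:B-|B|^2$, we obtain $\int|A|^2\ge\int\omega$. The usual Bochner identity for the compactly supported field $v$ is
\[
\int(\dv v)^2=\int\big(\partial_jv^i\,\partial_iv^j+\nabla^2V:v\otimes v\big).
\]
As $\partial_jv^i\,\partial_iv^j=|A|^2$, this proves \eqref{eq:key}.
\end{proof}

The functions $w$ are orthogonal to affine functions, by \eqref{eq:pairing}. The next lemma, proved in the Appendix, says that there is no other obstruction.

\begin{lemma}\label{lem:dense}
If $u\in L^2(\mu)$ is orthogonal to $\mathcal L(\mathcal L+1)\chi$ for all $\chi\in C_c^\infty(\R^n)$, then $u$ is affine.
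\end{lemma}

\subsection{A variance inequality modulo affine functions}

\begin{proposition}\label{prop:var}
Let $X\sim\mu=e^{-V}dx$ be regular. Let $f_1,\dots,f_k$ be smooth, convex, non-affine functions with $f_j,|\nabla f_j|\in L^2(\mu)$ and $\sum_j\nabla^2f_j\preceq\nabla^2V$. Suppose that $\nabla f_j\otimes\nabla f_j\preceq g_j\nabla^2f_j$ for integrable functions $g_j\ge0$, and put
\[
d_j=\EE\big[(X-\EE X)\cdot\nabla f_j(X)\big],\qquad e_j=\EE g_j(X).
\]
Then for all $\beta\in\R^k$,
\[
\inf_{\ell\ \mathrm{affine}}\ \EE\Big(\sum_j\beta_jf_j(X)-\ell(X)\Big)^2\le\sum_j\frac{\beta_j^2}{1/d_j+1/e_j}.
\]
\end{proposition}

\begin{proof}
By translation we may assume that $\mu$ is centered. Let $\eta_R(x)=\eta(x/R)$ be smooth cutoffs increasing to $1$. By Lemma \ref{lem:identities},
\[
\int\eta_R\,\tau:\nabla^2f_j\,d\mu=\int\eta_R\,x\cdot\nabla f_j\,d\mu-\int\Gamma(\eta_R,f_j)\,d\mu .
\]
The last term tends to zero because $\tau$ is bounded. Hence $d_j=\int\tau:\nabla^2f_j\,d\mu>0$.

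Fix $\chi\in C_c^\infty$ and let $c_j=\int wf_j\,d\mu$. Applying Cauchy--Schwarz to the last two expressions in \eqref{eq:pairing} gives
\[
c_j^2\le e_j\int\nabla^2f_j:v\otimes v\,d\mu,\qquad c_j^2\le d_j\int\nabla^2f_j:(M\tau^{-1}M)\,d\mu .
\]
Summing and using Lemma \ref{lem:bochner}, we get $\sum_jc_j^2(1/d_j+1/e_j)\le\int w^2d\mu$. Therefore
\[
\Big(\int w\sum_j\beta_jf_j\,d\mu\Big)^2\le\sum_j\frac{\beta_j^2}{1/d_j+1/e_j}\int w^2\,d\mu .
\]
By Lemma \ref{lem:dense}, this extends to every $w\in L^2(\mu)$ orthogonal to the affine functions. Taking the supremum over such $w$ of norm one finishes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:entropy}}\label{subs:proof1}

For use in Section \ref{sec:ext}, we fix a convex function $U:\R^n\to\R$ and prove the theorem with $h$ replaced by
\[
h_U(X):=h(X)-\EE U(X),
\]
assuming that $h_U(X)$ and $h_U(Y)$ are finite. Theorem \ref{thm:entropy} is the case $U=0$.

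Suppose first that $p<\infty$. Choose nonzero gauges $N_1=|\cdot|,N_2,N_3,\dots$ that are dense among all gauges for uniform convergence on the unit sphere. Fix $k\ge1$, and for $z\in\R^k$ define
\[
\Psi(z)=\min_{\xi\in\R^n}\ \log\int\exp\Big(-\sum_{j\le k}e^{z_j}N_j^p-U-\xi\cdot x\Big)dx .
\]
The integral is finite because $p>1$. Its logarithm is smooth in $(z,\xi)$. As a function of $\xi$ it is coercive with positive definite Hessian, so the minimizer and $\Psi$ depend smoothly on $z$. Let $X_z$ have the normalized density corresponding to the minimizer. Then $X_z$ is centered. By nonnegativity of relative entropy, every centered $X'$ with finite $p$-th moment satisfies
\begin{equation}\label{eq:gibbs}
h_U(X')\le\Psi(z)+\sum_{j\le k}e^{z_j}\,\EE N_j(X')^p,
\end{equation}
with equality for $X'=X_z$.

\begin{lemma}\label{lem:concave}
The function $\Psi$ is concave.
\end{lemma}

\begin{proof}
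Fix $z$ and its minimizer $\xi$. Put $f_j=e^{z_j}N_j^p$ and $F=\sum_j\beta_jf_j$. The Hessian of a partial minimum is a Schur complement, which here gives
\begin{equation}\label{eq:schur}
\nabla^2\Psi(z)\beta\cdot\beta=\inf_{\ell\ \mathrm{affine}}\EE\big(F(X_z)-\ell(X_z)\big)^2-\sum_j\beta_j^2\,\EE f_j(X_z).
\end{equation}

Let $f_j^\epsilon$ and $U^\epsilon$ be the convolutions of $f_j$ and $U$ with an even smooth probability density supported in the ball of radius $\epsilon\le1$. The probability measure with potential
\[
V^\epsilon=\sum_jf_j^\epsilon+U^\epsilon+\xi\cdot x+\tfrac\epsilon2|x|^2
\]
(up to an additive constant) is regular. By Minkowski's inequality, $(f_j^\epsilon)^{1/p}$ is convex. Hence
\[
\nabla f_j^\epsilon\otimes\nabla f_j^\epsilon\preceq\frac p{p-1}\,f_j^\epsilon\,\nabla^2f_j^\epsilon ,
\]
and Proposition \ref{prop:var} applies with $g_j=\frac p{p-1}f_j^\epsilon$.

Now let $\epsilon\downarrow0$. By Jensen's inequality, $V^\epsilon\ge\sum_jf_j+U+\xi\cdot x$. The functions $f_j^\epsilon$ and $\nabla f_j^\epsilon$ are bounded by a fixed polynomial and converge almost everywhere. So dominated convergence applies to every term. Since $X_z$ is centered and $x\cdot\nabla f_j=pf_j$,
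\[
d_j\to p\,\EE f_j(X_z),\qquad e_j\to\frac p{p-1}\,\EE f_j(X_z),\qquad \frac1{d_j}+\frac1{e_j}\to\frac1{\EE f_j(X_z)} .
\]
Thus \eqref{eq:schur} is at most zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:entropy}]
Let $\bar h=t\,h_U(X)+(1-t)h_U(Y)$, and put
\[
a_j=\EE N_j(X)^p,\qquad b_j=\EE N_j(Y)^p,\qquad m_j=a_j^tb_j^{1-t}.
\]
These numbers are positive, since $X,Y$ are centered with densities and $N_j\ge(u\cdot x)_+$ for some $u\ne0$. Given $z$, define $z',z''$ by $a_je^{z_j'}=b_je^{z_j''}=m_je^{z_j}$. Then $z=tz'+(1-t)z''$. Apply \eqref{eq:gibbs} to $X$ at $z'$ and to $Y$ at $z''$. By Lemma \ref{lem:concave},
\begin{equation}\label{eq:dual}
\bar h\le\Psi(z)+\sum_{j\le k}m_je^{z_j}\qquad\text{for all }z\in\R^k .
\end{equation}

Next we minimize
\[
J(z)=\Psi(z)+\sum_{j\le k}\big(m_je^{z_j}-k^{-2}z_j\big).
\]
Taking $X'$ uniform on a small centered ball in \eqref{eq:gibbs} gives $\Psi(z)\ge c-\frac12\sum_jm_je^{z_j}$ for some constant $c$. Hence $J$ is coercive and has a minimizer $z$. Put $Z_k=X_z$. Since $\partial_j\Psi(z)=-e^{z_j}\EE N_j(Z_k)^p$, we have
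\[
\EE N_j(Z_k)^p=m_j-k^{-2}e^{-z_j}\le m_j\qquad(j\le k).
\]
The equality case of \eqref{eq:gibbs}, together with \eqref{eq:dual}, gives $h_U(Z_k)\ge\bar h-1/k$.

The vectors $Z_k$ are bounded in $L^p$ with $p>1$. A subsequence therefore converges in law, with convergence of first moments, to a centered vector $Z$. By lower semicontinuity, $\EE N_j(Z)^p\le m_j$ for all $j$, and \eqref{eq:moments} follows by density. Moreover, $h_U$ is upper semicontinuous along this subsequence. Indeed, $h(Z_k)=\EE|Z_k|-D(Z_k\|\rho)+\mathrm{const}$ for the probability measure $\rho\propto e^{-|x|}dx$, relative entropy is lower semicontinuous, and $U$ is continuous with an affine minorant. Hence $h_U(Z)\ge\bar h$.

Finally, let $p=\infty$. Let $Z^{(r)}$ be the vector just constructed for the exponent $r=2,3,\dots$, and pass to a subsequential limit $Z$ in the same way. For each finite $q$,
\[
\|N(Z)\|_q\le\liminf_r\|N(Z^{(r)})\|_r\le\|N(X)\|_\infty^t\|N(Y)\|_\infty^{1-t}.
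\]
Letting $q\to\infty$ completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:stable}}

We first prove an entropic stability estimate for arbitrary bounded vectors.

\begin{proposition}\label{prop:stab}
Let $X_0,X_1$ be centered random vectors on $\R^m$ with finite entropies, taking values in convex bodies $K_0,K_1$. Then for every $\xi_0\in\R^m$,
\[
\log\int_{(K_0+K_1)/2}e^{-\xi_0\cdot x}dx-\frac{h(X_0)+h(X_1)}2\ \ge\ \frac{\dTV^2(X_0,X_1)}{25\,m}.
\]
\end{proposition}

\begin{proof}
Take a dense sequence of unit vectors $u_j$ beginning with the $2m$ signed coordinate vectors, and fix $k\ge2m$. For $a\in(0,\infty)^k$, let
\[
P(a)=\{x:u_j\cdot x\le a_j,\ j\le k\},\qquad \mathsf H(a)=\min_{\xi}\log\int_{P(a)}e^{-\xi\cdot x}dx .
\]
The minimum is attained because the origin is interior to $P(a)$. As in \eqref{eq:gibbs}, $\mathsf H(a)$ is the largest entropy of a centered vector with values in $P(a)$. Theorem \ref{thm:entropy} with $p=\infty$ therefore shows that $\mathsf H$ is concave in $(\log a_j)_j$. By scaling, $\mathsf H(e^sa)=\mathsf H(a)+ms$.

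Let $a^i_j=s_{K_i}(u_j)>0$, let $\bar a=(a^0+a^1)/2$, and put
\[
\Delta=\mathsf H(\bar a)-\frac{h(X_0)+h(X_1)}2 .
\]
As $k\to\infty$, the polytopes $P(\bar a)$ decrease to $(K_0+K_1)/2$. It thus suffices to prove $\dTV(X_0,X_1)\le5\sqrt{m\Delta}$ for each $k$.

Let $\xi$ attain the minimum in $\mathsf H(\bar a)$, and put $F(a)=\log\int_{P(a)}e^{-\xi\cdot x}dx$. Then $\mathsf H\le F$, with equality at $\bar a$. The function $F$ is nondecreasing, and it is concave by Pr\'ekopa's theorem. Taking a supergradient at $\bar a$, we find numbers $v_j\ge0$ such that
\begin{equation}\label{eq:tangent1}
F(a)\le\mathsf H(\bar a)+\sum_jv_j\Big(\frac{a_j}{\bar a_j}-1\Big).
\end{equation}
The right side is thus a smooth function that touches $\mathsf H$ from above at $\bar a$. Since $\mathsf H$ is concave in logarithmic coordinates, it lies below the tangent plane of that function in these coordinates:
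\begin{equation}\label{eq:tangent2}
\mathsf H(a)\le\mathsf H(\bar a)+\sum_jv_j\log\frac{a_j}{\bar a_j}.
\end{equation}
The choices $a=e^{\pm1}\bar a$ show that $\sum_jv_j=m$.

Write $a^0_j=\bar a_j(1+r_j)$ and $a^1_j=\bar a_j(1-r_j)$. Since $h(X_i)\le\mathsf H(a^i)$, averaging \eqref{eq:tangent2} over $a^0$ and $a^1$ gives $-\Delta\le\frac12\sum_jv_j\log(1-r_j^2)$. Hence $\sum_jv_jr_j^2\le2\Delta$. Let $a^*_j=\bar a_j(1+|r_j|)$. By \eqref{eq:tangent1} and Cauchy--Schwarz,
\begin{equation}\label{eq:envelope}
F(a^*)\le\mathsf H(\bar a)+\sqrt{2m\Delta}.
\end{equation}

Let $\rho_a$ be the probability measure proportional to $e^{-\xi\cdot x}$ on $P(a)$. Since $X_i$ is centered, $D(X_i\|\rho_{a^i})=F(a^i)-h(X_i)$. By concavity of $F$, these two relative entropies sum to at most $2\Delta$. Pinsker's inequality gives
\[
\sum_{i=0,1}\dTV(X_i,\rho_{a^i})\le\sqrt{2\Delta}.
\]
Next, $\rho_{a^i}$ is $\rho_{a^*}$ conditioned on $P(a^i)$, so
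\[
\dTV(\rho_{a^i},\rho_{a^*})=1-e^{F(a^i)-F(a^*)}\le F(a^*)-h(X_i).
\]
By \eqref{eq:envelope}, these two distances sum to at most $2\Delta+2\sqrt{2m\Delta}$. Altogether,
\[
\dTV(X_0,X_1)\le2\Delta+3\sqrt{2m\Delta}.
\]
If $\sqrt{m\Delta}\le1/5$, the right side is at most $5\sqrt{m\Delta}$. Otherwise there is nothing to prove.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stable}]
Write $f=e^{-V_0}$ and $g=e^{-V_1}$ with $V_i$ convex and lower semicontinuous. This changes the densities only on the boundaries of their supports, which does not affect the deficit. Let
\[
E_i=\{(x,s)\in\R^{n+1}:s\ge V_i(x)\}.
\]
The functions $e^{-s}1_{E_i}$ are probability densities whose $x$-marginals are $\mu$ and $\nu$, and
\begin{equation}\label{eq:epigraph}
\dPL{t}(\mu,\nu)=\log\int_{tE_0+(1-t)E_1}e^{-s}\,dx\,ds .
\end{equation}

Let $K_i$ be the intersection of $E_i$ with a centered ball of large radius $R$. Let $X_i$ have density $c_i^{-1}e^{-s}1_{K_i}$ and mean $(b_i,\sigma_i)$. Then $h(X_i)=\sigma_i+\log c_i$. Apply Proposition \ref{prop:stab} to the vectors $X_i-(b_i,\sigma_i)$, with $m=n+1$ and $\xi_0$ the last coordinate vector. The terms $\sigma_i$ cancel, and we obtain
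\[
\dPL{1/2}(\mu,\nu)-\tfrac12\log(c_0c_1)\ge\frac{\dTV^2\big(X_0-(b_0,\sigma_0),\,X_1-(b_1,\sigma_1)\big)}{25(n+1)} .
\]
As $R\to\infty$ we have $c_i\to1$ and $b_i\to0$. The $x$-marginals therefore converge to $\mu$ and $\nu$ in total variation. Taking marginals does not increase $\dTV$, so
\[
\dPL{1/2}(\mu,\nu)\ge\frac{\dTV^2(\mu,\nu)}{25(n+1)}\ge\frac{\dTV^2(\mu,\nu)}{50\,n}.
\]
By Pr\'ekopa's theorem, \eqref{eq:epigraph} is concave in $t\in[0,1]$, and it vanishes at both endpoints. Hence $\dPL{t}\ge2t(1-t)\dPL{1/2}$, which gives \eqref{eq:stable}.
\end{proof}

\section{Extensions}\label{sec:ext}

Section \ref{subs:proof1} allowed an arbitrary convex potential $U$. This gives two inequalities for general log-concave measures. For the Gaussian measure and symmetric bodies, the second was conjectured by Gardner and Zvavitch and proved by Eskenazis and Moschidis \cite{EMo}. The rescaling step in the proof below is borrowed from \cite{LMNZ}.

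\begin{theorem}
Let $\rho=e^{-U}dx$, where $U:\R^n\to\R$ is convex. Let $K,L$ be convex bodies with $\int_Kx\,d\rho=\int_Lx\,d\rho=0$. Then for all $t\in(0,1)$,
\begin{align*}
\rho(K^tL^{1-t})&\ge\rho(K)^t\rho(L)^{1-t},\\
\rho\big(tK+(1-t)L\big)^{1/n}&\ge t\rho(K)^{1/n}+(1-t)\rho(L)^{1/n}.
\end{align*}
\end{theorem}

\begin{proof}
A vector with values in a convex body $K'$ has $h_U\le\log\rho(K')$, with equality when its law is $\rho$ conditioned on $K'$. By Section \ref{subs:proof1} with $p=\infty$, for each $s\in(0,1)$ there is therefore a centered $Z\in K^sL^{1-s}$ with
\[
h_U(Z)\ge s\log\rho(K)+(1-s)\log\rho(L).
\]
The choice $s=t$ proves the first inequality.

For the second, let $\lambda=(t/s)^s\big((1-t)/(1-s)\big)^{1-s}$. The arithmetic-geometric mean inequality gives $\lambda\le1$ and $\lambda Z\in tK+(1-t)L$. Since $Z$ is centered,
\[
\EE U(\lambda Z)\le\lambda\EE U(Z)+(1-\lambda)U(0)\le\EE U(Z).
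\]
Hence $h_U(\lambda Z)\ge h_U(Z)+n\log\lambda$. With $a=\rho(K)^{1/n}$ and $b=\rho(L)^{1/n}$, we obtain
\[
\rho\big(tK+(1-t)L\big)^{1/n}\ge\lambda\,a^sb^{1-s}.
\]
For $s=ta/(ta+(1-t)b)$, the right side equals $ta+(1-t)b$.
\end{proof}

Differentiating our inequalities at an endpoint gives their Minkowski forms. Let $S_K$ be the surface area measure of $K$, and let $V_1(K,L)=\frac1n\int s_L\,dS_K$ be the first mixed volume.

\begin{proposition}
For centered convex bodies $K,L\subset\R^n$,
\[
\int s_K\log\frac{s_L}{s_K}\,dS_K\ge|K|\log\frac{|L|}{|K|}
\qquad\text{and}\qquad
\frac{V_1(K,L)}{|K|^{1-1/n}|L|^{1/n}}\ge1+\frac{\mathsf A(K,L)^2}{100\,n^2}.
\]
\end{proposition}

\begin{proof}
By Aleksandrov's lemma \cite[Section 7.5]{Sch}, the derivative of $|L^tK^{1-t}|$ at $t=0$ is the left side of the first inequality. That inequality thus follows from Corollary \ref{cor:logBM}. For the second we may assume $|K|=|L|=1$. The derivative of $\log|tL+(1-t)K|$ at $t=0$ is then $n(V_1(K,L)-1)$. By Theorem \ref{thm:stable}, it is at least $\mathsf A(K,L)^2/(100n)$.
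\end{proof}

The first inequality is the logarithmic Minkowski inequality for centered bodies. The second is, for convex sets, the quantitative anisotropic isoperimetric inequality of \cite{FMP10}, with the dependence on $n$ conjectured in \cite{Har}.

\appendix
\section{Two auxiliary estimates}

\begin{lemma}\label{lem:tensor}
Let $B$ be a symmetric matrix, and let $S,C$ be totally symmetric $3$-tensors with slices $S_j,C_j$. With $\alpha,\beta,\gamma$ as in the proof of Lemma \ref{lem:bochner},
\[
2|C|^2+4\alpha+\beta+\gamma\ge0 .
\]
\end{lemma}

\begin{proof}
After a rotation, $B=\operatorname{diag}(b_1,\dots,b_n)$. Put $m_{ijk}=(b_i+b_j+b_k)/3$. By the symmetry of $S$ and $C$,
\[
\alpha=\sum_{ijk}m_{ijk}S_{ijk}C_{ijk},\qquad
\beta+\gamma=\frac13\sum_{ijk}S_{ijk}^2\big(b_i^2+b_j^2+b_k^2+b_ib_j+b_jb_k+b_kb_i\big).
\]
Hence $2|C|^2+4\alpha+\beta+\gamma$ equals
\[
2\sum_{ijk}(C_{ijk}+m_{ijk}S_{ijk})^2+\frac1{18}\sum_{ijk}S_{ijk}^2\Big((b_i-b_j)^2+(b_j-b_k)^2+(b_k-b_i)^2\Big).\qedhere
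\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:dense}]
Norms and inner products are those of $L^2(\mu)$, and we may assume $\|u\|\le1$. By elliptic regularity $u$ is smooth, and $r=(\mathcal L+1)u$ satisfies $\mathcal Lr=0$.

We first show that $r\in L^2(\mu)$. Since $\tau$ is bounded, there are cutoffs $\eta\in C_c^\infty$ increasing to $1$ with $0\le\eta\le1$ and $\Gamma(\eta,\eta)\le1$. Put
\[
J=\|\eta^2r\|,\qquad I_r^2=\int\eta^6\,\Gamma(r,r)\,d\mu,\qquad I_u^2=\int\eta^2\,\Gamma(u,u)\,d\mu .
\]
Testing $\mathcal Lr=0$ against $\eta^6r$ gives $I_r\le6J$. Testing $\mathcal Lu=r-u$ against $\eta^2u$ gives $I_u^2\le1+J+2I_u$, so $I_u\le1+\sqrt{2+J}$. Testing the same equation against $\eta^4r$ gives
\[
J^2\le I_rI_u+4JI_u+J .
\]
Thus $J\le11+10\sqrt{2+J}$. This bounds $J$ independently of $\eta$, and so $r\in L^2(\mu)$.

The metric $\tau^{-1}\succeq\epsilon\mathrm I$ is complete on $\R^n$. Hence $\mathcal L$ is essentially self-adjoint on $C_c^\infty$ \cite[Section 3.2]{BGL}. Since $u,\mathcal Lu,r,\mathcal Lr\in L^2(\mu)$, both $u$ and $r$ lie in the domain of its closure. Choose $\chi_k\in C_c^\infty$ with $\chi_k\to u$ and $\mathcal L\chi_k\to\mathcal Lu$ in $L^2(\mu)$. By \eqref{eq:pairing} with $F=\chi_k$,
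\[
\int\tr\big((\tau\nabla^2\chi_k)^2\big)\,d\mu=\langle\mathcal L\chi_k,(\mathcal L+1)\chi_k\rangle\ \longrightarrow\ \langle\mathcal Lu,r\rangle=\langle u,\mathcal Lr\rangle=0 .
\]
So $\nabla^2\chi_k\to0$ locally in $L^2$, and therefore $\nabla^2u=0$.
\end{proof}

\end{document}
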